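\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,times}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Ques}[Thm]{Question}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\newenvironment{Pf}[1]{\trivlist\item[]{\it #1\@. }}{\hspace*{\fill}$\Box$\endtrivlist}
\newcommand{\cw}{\operatorname{cw}}
\newcommand{\A}{\mathcal A}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\title{Monotone sweeps and approximating the cutwidth of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the cutwidth of a weighted planar graph, or of a graph excluding any fixed minor, can be approximated within a constant factor in quasi-polynomial time. For arbitrary graphs with $n$ vertices we obtain the factor $O(\sqrt{\log n}\,\log\log n)$, also in quasi-polynomial time. The best earlier factors known to us, attained in polynomial time, are $O(\log n)$ and $\log^{1+o(1)}n$ respectively.

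The proof adapts to graphs the gluing of monotone homotopies along a shortest curve, due to Chambers and Rotman. It also gives constant-factor approximations, in quasi-polynomial time, for optimal sweepouts of triangulated surfaces and for the pathwidth of $3$-connected planar graphs.
\end{abstract}

\section*{Introduction.}

This article concerns \emph{monotone sweeps} of a graph $G=(V,E)$, in which a set grows from $\emptyset$ to $V$ one vertex at a time. Parallel edges are allowed. For disjoint $X,Y\subset V$ we write $e(X,Y)$ for the number, or the total weight, of the edges between them, and we put $f(X)=e(X,V\setminus X)$.

\begin{Def}
The \emph{width} of an ordering of $V$ is the maximum of $f$ over its initial segments. The \emph{cutwidth} of $G$ is the least width of an ordering. For $X\subset V$, we denote by $\cw(X)$ the cutwidth of the induced subgraph $G[X]$.
\end{Def}

Computing the cutwidth is NP-hard, even for planar graphs of maximum degree three \cite{MS}. The classical approximation algorithm of Leighton and Rao \cite{LR} finds a balanced cut, orders the two sides recursively, and concatenates the results. It relies on the following theorem.

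\begin{Thm}[\cite{ARV}, \cite{KPR}]\label{sparse}
Consider graphs of size polynomial in $n$, with nonnegative integer vertex weights $\nu$ bounded by a polynomial in $n$. A polynomial-time algorithm finds a set $S$ whose \emph{sparsity} $f(S)/\min\{\nu(S),\nu(V\setminus S)\}$ is within a factor $\alpha$ of the minimum. Here $\alpha=O(\sqrt{\log n})$ in general, and $\alpha=O(1)$ for graphs excluding a fixed minor.
\end{Thm}

The weighted form follows from the unweighted one by attaching leaves with heavy edges. The general algorithm is randomized. We repeat it so that all calls succeed with high probability, and we use no other randomness.

Recursive bisection loses a factor $O(\alpha\log n)$, because it pays for a cut at each of $\log n$ levels. This gives $O(\log n)$ for planar graphs and $O(\log^{3/2}n)$ in general. Bansal, Katzelnick and Schwartz \cite{BKS} improved the general bound to $\log^{1+o(1)}n$. For treewidth, on the other hand, no such loss occurs: the factors $O(1)$ and $O(\sqrt{\log n})$ are both available \cite{FHL}. Two questions result.

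\begin{Ques}\label{q1}
Can the cutwidth of planar graphs be approximated within a constant factor?
\end{Ques}

\begin{Ques}\label{q2}
Can the cutwidth of arbitrary graphs be approximated within a factor $o(\log n)$?
\end{Ques}

To our knowledge both were open even with quasi-polynomial time allowed. Our main theorem answers both in that setting.

\begin{Thm}\label{main}
Let $G$ be a graph with $n$ vertices and positive edge weights.
\begin{enumerate}
\item If $G$ excludes a fixed minor, then an ordering of width $O(\cw(V))$ can be found in time $n^{O(\log^3n)}$. The constants depend only on the excluded minor.
\item In general, an ordering of width $O(\sqrt{\log n}\,\log\log n)\cdot\cw(V)$ can be found in time $n^{O(\log^4n)}$.
\end{enumerate}
\end{Thm}

These algorithms do not run in polynomial time, and the polynomial-time versions of the two questions are not settled here.

The proof uses a decomposition theorem, for which we need a definition. Each edge has two \emph{ends}, one located at each of its vertices.

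\begin{Def}\label{hubs}
Let $V$ be partitioned into \emph{cells}, and let $F$ be the set of edges joining different cells. A \emph{system of hubs} is a partition $Z$ of the ends of the edges of $F$ into classes, called \emph{hubs}. The \emph{hub graph} $G'$ has vertex set $V\cup Z$. It arises from $G$ by replacing each $uv\in F$, whose ends at $u$ and $v$ belong to the hubs $z$ and $z'$, with the edges $uz$, $zz'$ and $z'v$. The middle edge is omitted if $z=z'$. We denote the cut function of $G'$ by $f'$.

For $S\subset V$ and $A\subset Z$, let $m(S,A)$ count the ends located in $S$ whose hub is not in $A$, together with the ends located outside $S$ whose hub is in $A$. Let $\pi(S)$ be the set of hubs that have more than half of their ends in $S$.
\end{Def}

The map $\pi$ preserves inclusion, and $\pi(S)$ minimizes $m(S,\cdot)$. Inspecting one edge of $F$ at a time gives
\begin{equation}\label{compare}
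\max\{f(S),m(S,A)\}\le f'(S\cup A)\le f(S)+2m(S,A).
\end{equation}
If $X$ lies in one cell, then $f'(X)=f(X)$. Throughout, $n$ is large and $L=\lceil\log_2n\rceil$.

\begin{Thm}\label{decomp}
Suppose that $G$ has between $2$ and $n$ vertices, at most $n^4$ edges, all of weight one, and cutwidth at most $w$. Let $k\ge w/L^3$ be a positive integer. In polynomial time we can partition $V$ into cells so that every cell $Q$ with more than one vertex satisfies $|Q|\le|V|/2$ and $f(Q)\le\kappa k$, and so that either $|F|\le2\kappa k$, or we also obtain a system of hubs with these properties:
\begin{enumerate}
\item $m(S,\pi(S))\le\beta f(S)$ for all $S\subset V$;
\item $f'(S\cup A)\ge k/4$ for all $S\subset V$ and all $A\subset Z$ other than $\emptyset$ and $Z$.
\end{enumerate}
In general $\kappa=2$ and $\beta=O(\sqrt{\log n}\,\log\log n)$. For graphs excluding a fixed minor, $\kappa$ and $\beta$ are constants. We take $\beta\ge1$.
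\end{Thm}

By the second property, only quasi-polynomially many sets of hubs can be cut off cheaply, so we can search for a good order of the hubs. One might then order each cell recursively and insert it near its hubs. This fails. A cell may contain a part of large cutwidth which an optimal sweep treats at a different time, when the rest of the cut is small. Ignoring this could cost $w$ at every level of the recursion.

Our remedy comes from the gluing theorem of Chambers and Rotman \cite{CR}. They push a monotone homotopy to one side of the shortest curve in an annulus, which does not lengthen it, and then join two homotopies along that curve. We push the boundary of each cell inwards, across regions that are cheap to sweep, for as long as the boundary gets shorter. The final boundary plays the role of the shortest curve: every cheap sweep can be pushed off the region behind it at little cost. That region can then be postponed, and the separate sweeps can be glued along minimum cuts.

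\subsection{Earlier work}

Cutwidth can be computed exactly for unweighted trees \cite{Y}, and in linear time when it is bounded \cite{TSB}. For general graphs a constant factor in polynomial time would contradict the Small Set Expansion Hypothesis \cite{WAPL}. For pathwidth, a logarithmic loss was avoided on graphs of small treewidth in \cite{GJNW}.

Several of our ingredients have precedents. Uncrossing a sweep with a minimum cut underlies the monotonicity proof of Bienstock and Seymour \cite{BS} and the commitments of Tamaki \cite{T}. Dividing a sweep at its low points goes back to the typical sequences of Bodlaender and Kloks \cite{BK}. Splitting along sparse cuts until the boundary is well linked is the method of \cite{R} and \cite{CKS}, and Chuzhoy \cite{C} combined it with local improvement of a partition. The contraction of stars in Section 1 follows \cite{CHW}.

\bigskip
\noindent{\bf\large Applications.}

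\noindent(1) {\bf Sweepouts of surfaces.} Sweep out a closed triangulated surface with given edge lengths by adding one triangle at a time. The least possible maximal length of the boundary is the cutwidth of the weighted dual graph. For fixed genus, Theorem \ref{main} approximates it within a constant factor.

\noindent(2) {\bf Pathwidth.} On graphs of bounded degree, pathwidth and cutwidth agree up to a constant factor, so Theorem \ref{main} applies to pathwidth. Its first part also applies to the pathwidth of every simple $3$-connected plane graph, through the medial graph (compare \cite{FT}).

Indeed, the vertices of the medial graph are the edges of $G$, and its edges are the corners of faces. Given a set of edges of $G$, let $X$ be the set of vertices meeting both it and its complement. At least $2|X|$ corners are cut. The cut corners form a simple bipartite plane graph between $X$ and the faces, in which every face has even degree. Two vertices share at most two faces, so by Euler's formula the faces of degree two account for at most $12|X|$ corners, and the others for at most $4|X|$. Finally, the minimum over edge orderings of the largest $|X|$ differs from the pathwidth by at most one, and an edge ordering yields the corresponding path decomposition.

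\section{Proof of Theorem \ref{decomp}}

We treat arbitrary graphs (Case A) and graphs excluding a fixed minor (Case B) together, except in Step 2. In Case A put $\kappa=2$, $c=5$ and $\epsilon=0$. In Case B, Mader's theorem \cite{M} gives an integer $a\ge1$, depending only on the excluded minor, such that every simple minor of $G$ has a vertex of degree at most $a$. We then put
$$\kappa=6(6a+1),\qquad c=32a+1,\qquad\epsilon=\frac1{12a}.$$

\begin{Pf}{Proof}
We maintain a partition satisfying the conditions on cells, starting with single vertices. Its \emph{potential} is
$$\Phi=\sum_Q\psi(f(Q)),\qquad\psi(x)=x+\epsilon\max\{x-k,0\}.$$
The function $\psi$ is superadditive, and its slope lies between $1$ and $1+\epsilon$. Each round below either finishes or lowers $\Phi$ by at least a positive constant, after which we begin a new round. Initially $\Phi\le4|E|$, so there are polynomially many rounds.

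Let $\mu(X)$ be the number of ends of edges of $F$ located in $X$. Thus $\mu(Q)=f(Q)$ for a cell $Q$. If $|F|\le2\kappa k$ we finish, so assume that $\mu(V)>4\kappa k$.

\medskip\noindent{\bf Step 1.} Call $X$ \emph{absorbable} if $|X|\le|V|/2$, $f(X)\le\kappa k$ and $\mu(X)>3f(X)$. We show that an absorbable set allows us to lower $\Phi$.

Let $\sigma(X)$ be the number of edges of $F$ inside $X$, minus the number of edges outside $F$ that leave $X$. Then
$$\sigma(X)\ge\mu(X)/2-f(X)>f(X)/2.$$
Suppose that some cell $Q$ has $f(Q\setminus X)>f(Q)$. This means that $x=e(Q\cap X,Q\setminus X)$ exceeds $e(Q\cap X,V\setminus Q)$, and hence exceeds $y=e(Q\cap X,X\setminus Q)$. Replacing $X$ by $X\setminus Q$ raises $\sigma$ by $x-y$ and lowers $f$ by at least $x-y$. After repeating this, we have $f(Q\setminus X)\le f(Q)$ for every cell, and still $\sigma(X)>f(X)/2$.

Now $X$ and the nonempty sets $Q\setminus X$ form an admissible partition. It has $\sigma(X)$ fewer edges between cells, so $\sum_Q\bigl(f(Q)-f(Q\setminus X)\bigr)=2\sigma(X)+f(X)$. Therefore $\Phi$ falls by at least $2\sigma(X)-\epsilon f(X)\ge\sigma(X)\ge1$.

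Since $\mu(V)>4\kappa k$, we also have the following observation:
\begin{equation}\label{large}
\text{if $|X|>|V|/2$ and $\mu(X),f(X)\le\kappa k$, then $V\setminus X$ is absorbable.}
\end{equation}

\medskip\noindent{\bf Step 2.} For $v\in U$ put $\nu_U(v)=\mu(v)+e(\{v\},V\setminus U)$. The total weight of $U$ is $\nu(U)=\mu(U)+f(U)$. Let $\phi\le1/4$ be a positive number chosen below. We call $U$ \emph{linked} if, for every $S$,
$$\min\{\nu_U(U\cap S),\nu_U(U\setminus S)\}\le\frac{2\alpha}{\phi}\,e(U\cap S,U\setminus S).$$
We will either lower $\Phi$, or find disjoint linked sets $U_1,\dots,U_p$ with $\mu(U_i)\ge k$ such that the set $R$ of remaining vertices satisfies
\begin{equation}\label{route}
\mu(X)\le c\,f(X)\qquad\text{for all }X\subset R.
\end{equation}
One minimum cut computation finds a set $X\subset R$ minimizing $cf(X)-\mu(X)$, and so tests (\ref{route}).

\medskip\noindent{\bf Case A.} Begin with no linked sets. Suppose that $X\subset R$ has $\mu(X)>5f(X)$. We divide $X$ into pieces. If a piece $U$ has $\nu(U)>2k$, we apply Theorem \ref{sparse} to $G[U]$ with weights $\nu_U$, and we split $U$ if the cut found has sparsity at most $\phi$. Each final piece is linked or has $\nu(U)\le2k$.

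Put $\phi(t)=\min\{\phi,3\alpha w/t\}$. We claim that a cut used to split $U$ has sparsity at most $\phi(\nu(U))$. This is clear if $\nu(U)<12w$. Otherwise, note that degrees are at most $2w$, so $\nu_U(v)\le4w$. Some initial segment of an optimal ordering of $U$ therefore carries between one third and two thirds of the weight. Its sparsity is at most $3w/\nu(U)$, and the claim follows.

Let $\rho(x)=1$ for $x\le k$, and $\rho(x)=1+16\int_k^x\phi(t)\,dt/t$ for $x>k$. Then
$$\rho\le1+16\phi\bigl(1+\ln(3\alpha L^3/\phi)\bigr).$$
We can thus choose $\phi=\Theta(1/\log\log n)$ with $\rho\le1.1$. Consider a split of a piece of weight $x>2k$ into sides of weights $x_1\le x_2$, joined by $y\le\phi(x)x_1$ edges. The new pieces have weights $x_1+y\le3x/4$ and $x_2+y\le x$. As $\rho(x)-\rho(3x/4)\ge4\phi(x)$,
$$(x_1+y)\rho(x_1+y)+(x_2+y)\rho(x_2+y)\le x\rho(x)+4y-4\phi(x)x_1\le x\rho(x).$$
Hence the final pieces satisfy $\sum\nu(U)\le1.1\,\nu(X)$, that is,
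$$\sum f(U)\le1.1f(X)+0.1\mu(X)<\mu(X)/3.$$
So some piece has $\mu(U)>3f(U)$. If $\nu(U)\le2k$, then $U$ or its complement is absorbable, by (\ref{large}). Otherwise $U$ is linked and $\mu(U)\ge k$. In that event we add $U$ to our list, remove it from $R$, and test (\ref{route}) again. This happens at most $n$ times.

\medskip\noindent{\bf Case B.} Put $\phi=\epsilon/(8\kappa)$, and call a cell \emph{heavy} if $f(Q)\ge2k$. Apply Theorem \ref{sparse}, with weights $\mu$, to each heavy cell with more than one vertex. Suppose that we find sides of weights $1\le x_1\le x_2$ joined by $y\le\phi x_1$ edges. Then $x_2\ge k$, and $y\le(\epsilon/8)\min\{x_1,k\}$ because $x_1\le\kappa k$. Both sides are admissible cells, and splitting lowers $\Phi$ by
$$\psi(x_1+x_2)-\psi(x_1+y)-\psi(x_2+y)\ge\epsilon\min\{x_1,k\}-4y\ge\epsilon/2.$$
If no such cut is found, then every heavy cell is linked, since $\nu_Q=2\mu$ on a cell $Q$. We take the heavy cells as the sets $U_i$.

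Suppose that (\ref{route}) fails, and let $X\subset R$ minimize $cf(X)-\mu(X)$. We will lower $\Phi$. For a cell $Q\subset R$ put $x_Q=e(Q\cap X,Q\setminus X)$. We have
$$f(X\setminus Q)\le f(X)-x_Q+f(Q),\qquad\mu(X\setminus Q)\ge\mu(X)-f(Q),$$
so minimality gives $x_Q\le2f(Q)$. Divide each such $Q$ into $Q\setminus X$ and the connected components of $G[Q\cap X]$. Each of these pieces has $f\le3f(Q)<6k$. The potential rises by at most $4\sum x_Q\le4f(X)$.

Let $\omega$ be the number of edges between different pieces contained in $X$. Then $\omega\ge(\mu(X)-f(X))/2>16af(X)$. The sum of $f$ over these pieces is $\Sigma=2\omega+f(X)\le3\omega$. Contracting them gives a minor of $G$, so they can be listed with each piece adjacent to at most $a$ later ones.

Let each piece that has a later neighbour choose the one to which it has the most edges. The chosen bundles contain at least $\omega/a$ edges. Cancel the choice of a piece $U$ if its bundle has fewer than $f(U)/(6a)$ edges. This loses at most $\omega/(2a)$ edges. The remaining choices form a rooted forest. Keeping either those made at even depth or those made at odd depth, we obtain disjoint stars whose bundles contain at least $\omega/(4a)$ edges.

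In a star with centre $U_0$, the sum of $f$ over the leaves is at most $6af(U_0)$. The sum over the whole star is therefore at most $\kappa k$, and this bounds both $f$ and $\mu$ of its union. If some union has more than $|V|/2$ vertices, we return to the original partition and use (\ref{large}). Otherwise we merge each star into one cell. The contribution of $X$ to the potential was at least $\Sigma$, and it is now at most
$$(1+\epsilon)\Bigl(\Sigma-\frac{\omega}{2a}\Bigr)\le\Sigma-\frac{\omega}{4a}.$$
Altogether $\Phi$ falls by at least $\omega/(4a)-4f(X)\ge1/(4a)$.

\medskip\noindent{\bf Step 3.} We now form the hubs. By (\ref{route}) and the max-flow min-cut theorem, every end located in $R$ can be joined by a path to $\bigcup U_i$, with no edge used more than $c$ times. Stop each path when it first enters $\bigcup U_i$. The hub $z_i$ consists of the ends located in $U_i$, which we give trivial paths, and the ends whose paths stop in $U_i$. It has at least $k$ ends, and at most $c\,\nu_{U_i}(v)$ paths stop at a vertex $v\in U_i$.

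Given $S$, let $A$ consist of the hubs $z_i$ for which $S$ contains more than half of the weight of $U_i$. An end counted by $m(S,A)$ has a path that either crosses the boundary of $S$ or stops on the lighter side of its $U_i$. The sets $U_i$ are disjoint and linked, so
$$m(S,\pi(S))\le m(S,A)\le c\,(1+2\alpha/\phi)f(S).$$
This is Property 1, with $\beta=c(1+2\alpha/\phi)$.

We test Property 2 by computing minimum cuts between pairs of hubs. If it fails for $S\cup A$, then (\ref{compare}) shows that $f(S)<k/4$, and that both $S$ and $V\setminus S$ contain more than $3k/4$ ends. The smaller of these two sets is absorbable. If Property 2 holds, we finish.
\end{Pf}

\section{Proof of Theorem \ref{main}}

We use three elementary facts without further comment. Restricting an ordering to a subset does not increase its width. The cut of a union, intersection or difference of two sets is at most the sum of their cuts. Lastly, if nested sets with cuts at most $\Gamma$ divide a graph into blocks, each ordered with width at most $W$, then the concatenation has width at most $W+2\Gamma$.

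We may assume that $G$ is connected. Scale the weights so that the largest is $n^2$, and round them up to integers. This adds at most $n^2\le\cw(V)$ to each cut, so it costs a factor of at most two. We now regard $G$ as a graph with at most $n^4$ edges of weight one. We try every integer $w$ between $n^2$ and $n^4$, abandon runs that exceed the time bound, and keep the best ordering. It suffices to analyse the run with $w=\cw(V)$. Put
$$k=\lceil w/L^3\rceil,\qquad b=\kappa kL,\qquad\Delta=510\beta bL,\qquad\delta=\frac1{8L},\qquad\theta=\frac{1+\delta}{1-\delta}.$$
Then $\theta^L\le2$ and $L\Delta=O(\beta w)$.

Apply Theorem \ref{decomp} to $G$, then to the subgraph induced by each cell, and so on down to single vertices. This yields a hierarchy of fewer than $2n$ sets. The \emph{height} of a set $P$ in it is $h=\lceil\log_2|P|\rceil\le L$, and its cells have smaller height. Each level adds at most $\kappa k$ boundary edges, so $f(P)\le b$ whenever $|P|>1$. In this section $f$ is always the cut function of $G$, while $g$ is that of $G[P]$. The symbols $F$, $Z$, $G'$, $f'$, $m$ and $\pi$ refer to the decomposition of $G[P]$.

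The next definition describes the analogue of a shortest curve.

\begin{Def}
A set $Y\subset V$ is \emph{$(j,\vartheta)$-stable} if every $H\subset Y$ with $\cw(H)\le j$ satisfies
$$e(H,V\setminus Y)\le\vartheta\,e(H,Y\setminus H).$$
\end{Def}

For $\vartheta=1$, this says that the boundary of $Y$ cannot be shortened by pushing it across a set of cutwidth at most $j$. Adding the inequalities shows that a disjoint union of $(j,\vartheta)$-stable sets is $(j,\vartheta)$-stable.

\begin{Def}
A set $P$ of height $h$ is \emph{solved} if, for every $j\in\{0,\dots,w\}$, we have found a $(j,\theta^h)$-stable set $Y(P,j)\subset P$ and an ordering of $P\setminus Y(P,j)$ of width at most $1000\beta j+h\Delta$.
\end{Def}

Single vertices are solved by taking $Y(P,j)=\emptyset$. Suppose that all cells $Q$ of $P$ are solved, and put
$$Y_i=\bigcup_QY(Q,i),\qquad B_i=1000\beta i+(h-1)\Delta,\qquad M_j=B_j+500\beta b.$$
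The set $Y_i$ is $(i,\theta^{h-1})$-stable. Concatenating the orderings of the cells gives an ordering of $P\setminus Y_i$ whose width, without the edges of $F$, is at most $B_i$. If $|F|\le2\kappa k$, this solves $P$ with $Y(P,j)=Y_j$. Otherwise $P$ has hubs, and for $A\subset Z$ we put
$$V(A,i)=(P\setminus Y_i)\cup A.$$
Two lemmas handle this case. The first shows that our orderings compete with every cheap sweep in $P$. The second uses them to find a stable set.

\begin{Lem}\label{table}
Suppose that $P$ has hubs and that its cells are solved. In time $n^{O(\beta L^3)}$ we can find a family $\A$ of subsets of $Z$ and, for all $A\in\A$ and $i\in\{0,\dots,w\}$, an ordering of $G'[V(A,i)]$ whose width $W(A,i)$ has the following property. If $H\subset P$, $\cw(H)\le j\le w$ and $f(H)\le2b$, then
$$\pi(H)\in\A\qquad\text{and}\qquad W(\pi(H),j)\le M_j.$$
\end{Lem}

\begin{Lem}\label{push}
Under the same hypotheses, $P$ can be solved in time $n^{O(\beta L^3)}$.
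\end{Lem}

We first deduce the theorem, and then prove the lemmas.

\begin{Pf}{Proof of Theorem \ref{main}}
Working upwards through the hierarchy, we solve all cells $Q$ of $P=V$. The set $Y=Y(Q,w)$ has cutwidth at most $w$, so we may take $H=Y$ in the definition of stability. This gives $f(Y)=0$. Since $G$ is connected and $Y\ne V$, we conclude that $Y=\emptyset$. Thus $Y_w=\emptyset$.

If $|F|\le2\kappa k$, concatenation gives an ordering of $V$ of width at most $B_w+2\kappa k$. Otherwise Lemma \ref{table}, applied to $H=V$ and $j=w$, gives an ordering of all of $G'$ of width at most $M_w$. By (\ref{compare}), its restriction to $V$ has width at most $M_w$ in $G$. In both cases the width is $O(\beta w)$, and the time is $n^{O(\beta L^3)}$. The two values of $\beta$ in Theorem \ref{decomp} give the two statements.
\end{Pf}

\subsection{Proof of Lemma \ref{table}}

\noindent{\bf The family $\A$.} Put
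$$\gamma(A)=\min_{S\subset P}f'(S\cup A),\qquad\A=\{A\subset Z:\gamma(A)\le64\beta(w+b)\}.$$
To bound $|\A|$, double every edge of $G'$. By a theorem of Lov\'asz \cite{L}, in a graph with all degrees even, the edges at any vertex can be split off in pairs without changing the edge-connectivity between any two other vertices. Do this successively at all vertices of $P$. Splitting off increases no cut. We obtain a graph on $Z$ in which the cut of $A$ is at most $2\gamma(A)$, and in which, by Property 2, every nontrivial cut is at least $k/2$.

A connected graph with at most $n$ vertices has $n^{O(r)}$ cuts of size at most $r\ge1$ times the minimum \cite{KS}. Hence $|\A|\le n^{O(\beta L^3)}$. To list $\A$, decide the hubs one at a time, and keep a partial decision only if a minimum cut computation shows that it extends to a member of $\A$, as in \cite{VY}.

\medskip\noindent{\bf Three ways to build orderings.} Recall that $G'[P\setminus Y_i]$ has a known ordering of width at most $B_i$.

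\emph{Starting.} Insert the hubs of $A$ anywhere in that ordering. A hub with $x$ ends meets at most $2x$ edges of $G'$. Writing $\|A\|$ for the total number of ends in the hubs of $A$, we get
\begin{equation}\label{start}
W(A,i)\le B_i+2\|A\|.
\end{equation}

\emph{Postponing.} Given $i$ and $i'$, find a set $U$ with $A\subset U\subset V(A,i')$ that minimizes $f'(U)$, and call the minimum $\Psi(A,i')$. Order $V(A,i)\cap U$ first, using the ordering of $V(A,i')$. The rest of $V(A,i)$ lies in $P\setminus Y_i$, and we order it afterwards. This gives
\begin{equation}\label{postpone}
W(A,i)\le\max\{W(A,i'),B_i\}+\Psi(A,i').
\end{equation}

\emph{Gluing.} Let $\emptyset=A_0\subset\dots\subset A_r=A$ be members of $\A$ whose consecutive differences also lie in $\A$. Let $N_s$ be the smallest set with $N_s\cap Z=A_s$ and $f'(N_s)=\gamma(A_s)$. By submodularity,
$$f'(N_s\cap N_{s+1})\le f'(N_s)+f'(N_{s+1})-f'(N_s\cup N_{s+1})\le f'(N_s),$$
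so $N_s\subset N_{s+1}$. The sets $N_1,\dots,N_{r-1}$ divide $V(A,i)$ into $r$ blocks, and the $s$th block lies in $V(A_s\setminus A_{s-1},i)$. Concatenating gives
\begin{equation}\label{glue}
W(A,i)\le\max_sW(A_s\setminus A_{s-1},i)+2\max_s\gamma(A_s).
\end{equation}
For each bound on the second maximum, a chain minimizing the first is a bottleneck path in a directed graph with vertex set $\A$.

We store the best ordering found for each pair $(A,i)$, and apply these constructions until none of them improves a stored ordering. Widths are polynomially bounded integers, so this takes time polynomial in $n$ and $|\A|$. At the end, (\ref{start}), (\ref{postpone}) and (\ref{glue}) all hold.

\medskip\noindent{\bf Levels and hills.} Now fix $H$ and $j$ as in the lemma; we may assume $H\ne\emptyset$. Let $\emptyset=S_0\subset\dots\subset S_{|H|}=H$ be the initial segments of an optimal ordering of $H$. Put $q_t=e(S_t,H\setminus S_t)\le j$, and let $q_t(Q)$ count those of these edges that lie inside the cell $Q$. Define the \emph{level} at time $t$ by
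$$\ell_t=q_t-\max_Qq_t(Q).$$
If the maximum is positive, let $Q_t$ be a cell attaining it. Otherwise let $Q_t=\emptyset$. Since $Q_t$ is not a single vertex, $g(Q_t)\le b$, and so $Q_t$ contains at most $b$ ends.

Let $T_t=S_t\setminus Q_t$. An edge of $G[P]$ leaving $T_t$ goes to $Q_t$, or leaves $H$, or is counted by $\ell_t$. Thus $g(T_t)\le\ell_t+3b$. Using the minimizing property of $\pi$ and then Property 1,
$$m(T_t,\pi(S_t))\le m(S_t,\pi(S_t))+b\le m(S_t,\pi(T_t))+b\le\beta g(T_t)+2b.$$
By (\ref{compare}), the set $U_t=T_t\cup\pi(S_t)$ has $f'(U_t)\le3\beta\ell_t+13\beta b$. For $\lambda\ge b$ it follows that
\begin{equation}\label{low}
f'(U_t)\le16\beta\lambda\qquad\text{whenever }\ell_t\le\lambda.
\end{equation}

Let $\lambda$ range over $b,2b,4b,\dots,\lambda^*$, where $\lambda^*$ is the first of these numbers that is at least $j$. Then $\lambda^*\le\max\{b,2j\}$. For $s<t$ write $A_{st}=\pi(S_t)\setminus\pi(S_s)$. If $\ell_s,\ell_t\le\lambda$, the set $U_t\setminus U_s$ shows that
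\begin{equation}\label{chain}
\gamma(A_{st})\le32\beta\lambda.
\end{equation}
In particular $A_{st}\in\A$. Since $\ell_0=\ell_{|H|}=0$, this includes $\pi(H)$.

A \emph{$\lambda$-hill} is a pair $s<t$ with $\ell_s,\ell_t\le\lambda$ and $\ell_u>\lambda$ for all $s<u<t$. Put $i_\lambda=\max\{j-\lambda,0\}$. We claim that every $\lambda$-hill satisfies
\begin{equation}\label{pushoff}
\Psi(A_{st},i_\lambda)\le136\beta\lambda.
\end{equation}
To see this, let $J=(S_t\setminus S_s)\setminus(Q_s\cup Q_t)$ and
$$U=J\cup A_{st}=(U_t\setminus U_s)\setminus(Q_s\cup Q_t).$$
By (\ref{low}), $f'(U)\le32\beta\lambda+2b\le34\beta\lambda$. For every cell $Q$ and every $s<u<t$ we have $q_u(Q)\le q_u-\ell_u<j-\lambda$. Therefore $\cw(J\cap Q)\le i_\lambda$.

We now push $U$ off the stable sets. Apply the stability of $Y(Q,i_\lambda)$ to $J_Q=J\cap Y(Q,i_\lambda)$. As $\theta^{h-1}\le2$,
$$f'(J_Q)=g(J_Q)\le f(J_Q)\le3\,e\bigl(J_Q,\,Y(Q,i_\lambda)\setminus J\bigr).$$
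The edges on the right lie inside $Q$, so they are edges of $G'$, and they leave $U$. Summing over the cells gives $f'(U\setminus Y_{i_\lambda})\le4f'(U)$, which proves (\ref{pushoff}).

\medskip\noindent{\bf The induction.} We prove, by downward induction on $\lambda$, that every $\lambda$-hill satisfies
\begin{equation}\label{induct}
W(A_{st},i_\lambda)\le M_j-400\beta\lambda.
\end{equation}
For $\lambda=\lambda^*$ all levels are at most $\lambda$, so $S_t=S_s\cup\{v\}$ for one vertex $v$. An end in a hub of $A_{st}$ is located at $v$, or is counted by $m(S_s,\pi(S_s))$ or by $m(S_t,\pi(S_t))$. Both $g(S_s)$ and $g(S_t)$ are at most $j+2b\le3\lambda^*$, and $g(\{v\})$ is at most their sum. Hence $\|A_{st}\|\le12\beta\lambda^*$. By (\ref{start}),
$$W(A_{st},0)\le B_0+24\beta\lambda^*\le M_j-400\beta\lambda^*,$$
where the last inequality uses $\lambda^*\le\max\{b,2j\}$.

Assume (\ref{induct}) for $\lambda$. Let $s<t$ have levels at most $\lambda$, and let $i$ be such that $B_i\le M_j-400\beta\lambda$. The times $s=u_0<\dots<u_r=t$ of level at most $\lambda$ divide this interval into $\lambda$-hills. For each of them, (\ref{postpone}), (\ref{pushoff}) and (\ref{induct}) give
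$$W(A_{u_{p-1}u_p},i)\le M_j-264\beta\lambda.$$
Gluing along the chain of sets $A_{su_p}$, and using (\ref{chain}), we obtain
\begin{equation}\label{step}
W(A_{st},i)\le M_j-200\beta\lambda.
\end{equation}

If $\lambda>b$, then $\lambda/2<j$ and $B_{i_{\lambda/2}}=B_j-500\beta\lambda$. So (\ref{step}) applies to each $(\lambda/2)$-hill with $i=i_{\lambda/2}$, and it is exactly (\ref{induct}) for $\lambda/2$. This completes the induction. Finally, take $\lambda=b$, $s=0$, $t=|H|$ and $i=j$, which is allowed because $B_j=M_j-500\beta b$. Then (\ref{step}) gives $W(\pi(H),j)\le M_j$. \hfill$\Box$

\subsection{Proof of Lemma \ref{push}}

Fix $j$, and put $\eta=\delta/\beta$. For $A\subset Z$ and $X\subset P$, let $\mu_A(X)$ count the ends located in $X$ whose hub is not in $A$.

Start with $Y=P$. Look for a set $A\in\A$ with $W(A,j)\le M_j$, and a set $X\subset Y\setminus Y_j$, such that
\begin{equation}\label{improve}
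f(Y\setminus X)+\eta\,\mu_A(X)<f(Y).
\end{equation}
For each $A$ this is one minimum cut computation. If we find such a pair, we replace $Y$ by $Y\setminus X$ and repeat. The integer $f(Y)$ starts at no more than $b$ and decreases at every step, so there are at most $b$ steps. Let $Y(P,j)$ be the final set $Y$. It contains $Y_j$.

We first order $P\setminus Y$. Each removed set $X$ lies in $V(A,j)$ and has $\mu_A(X)\le b/\eta$. Restrict the stored ordering of $V(A,j)$ to $X$. Apart from at most $\mu_A(X)$ exceptions, the edges of $G[X]$ correspond to edge-disjoint paths in $G'[V(A,j)]$. The restriction therefore has width at most $M_j+b/\eta$ in $G[X]$. The successive sets $Y$ have cuts at most $b$, so concatenating in the order of removal gives width at most
$$M_j+b/\eta+2b\le1000\beta j+h\Delta.$$

It remains to prove stability. Let $H\subset Y$ have $\cw(H)\le j$, and write $H_0=H\cap Y_j$ and $H_1=H\setminus Y_j$. Put $x=e(H_1,V\setminus Y)$ and $y=e(H_1,Y\setminus H_1)$, so that $f(H_1)=x+y$. We claim that $x\le\theta y$.

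If $f(H_1)>2b$, this is clear because $x\le f(Y)\le b$. Otherwise Lemma \ref{table} shows that $A=\pi(H_1)$ belongs to $\A$ and has $W(A,j)\le M_j$. Property 1 gives $\mu_A(H_1)\le\beta f(H_1)$. Since (\ref{improve}) fails for $X=H_1$,
$$x-y=f(Y)-f(Y\setminus H_1)\le\delta(x+y),$$
and the claim follows.

On the other hand, the stability of $Y_j$ gives
$$e(H_0,V\setminus Y)+e(H_0,H_1)\le e(H_0,V\setminus Y_j)\le\theta^{h-1}e(H_0,Y\setminus H).$$
Combining the two estimates,
\begin{align*}
e(H,V\setminus Y)&\le e(H_0,V\setminus Y)+\theta\,e(H_0,H_1)+\theta\,e(H_1,Y\setminus H)\\
&\le\theta^h\,e(H,Y\setminus H).
\end{align*}
Thus $Y$ is $(j,\theta^h)$-stable, and $P$ is solved. \hfill$\Box$

\end{document}
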